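\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.3in]{geometry}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ind}[1]{\mathbf{1}\{#1\}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Open Question}

\begin{document}

\title[The frog model with drift on transitive graphs]{Recurrence and transience for the frog model\\ with drift on transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the frog model, particles move as independent copies of a Markov chain and wake the sleeping particles they meet. We determine exactly which transitive chains of finite range, reversible or not, make the model recurrent at high density. The only exceptions are transient chains on graphs of linear growth and chains whose transition matrix has column sums less than one. In particular, on a finitely generated group that is not virtually cyclic, no drift prevents recurrence at high density. This remains true for unbounded steps with a moment of some positive order, but we give a random walk on the free group for which the model is transient at every density.

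On nonamenable graphs the proof uses no symmetry. We show by induction on the radius that a woken ball wakes a larger one, by sending smaller woken balls upstream along the paths of the reversed chain.
\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be the transition matrix of an irreducible Markov chain on a countably infinite set $V$ with a marked vertex $o$. The frog model driven by $P$ starts with $\eta(x)$ sleeping particles, called frogs, at each $x\in V$, and with one further frog awake at $o$. Frogs that are awake move as independent copies of the chain, and they wake all frogs at every vertex they occupy. Except where we say otherwise, the $\eta(x)$ are independent Poisson variables whose common mean $\lambda$ is the \emph{density}. A realization is \emph{recurrent} if $o$ receives infinitely many visits, and \emph{transient} if not. We say that $P$ has a \emph{recurrent phase} if the model is almost surely recurrent for all large $\lambda$.

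Which chains have a recurrent phase? When the chain has a drift, the frogs that are likely to reach $o$ sleep upstream of it, where the frogs already awake are unlikely to go. On $\ZZ$ this rules out recurrence at every density \cite{GS}, while on $\ZZ^d$ with $d\geq2$ recurrence can survive a drift \cite{DGHPW}. Kosygina and Zerner \cite{KZ} proved that recurrence has probability $0$ or $1$ for every transitive chain, but their theorem does not say which alternative holds.

We answer the question for all transitive chains of finite range. There are two obstructions to a recurrent phase: the state space may be one-dimensional, or the chain may spread the frogs out so quickly that they would visit $o$ finitely often even if all of them were awake. We prove that there are no others.

\subsection*{Background on recurrence and drift}

For simple random walk, Telcs and Wormald \cite{TW} proved recurrence on $\ZZ^d$ with one frog per site. Hoffman, Johnson, and Junge showed that this model is recurrent on the binary tree and transient on the $d$-ary tree for $d\geq5$ \cite{HJJ17}, and that the Poisson model has both phases on every $d$-ary tree \cite{HJJ16}. Michelen and Rosenberg \cite{MR} extended the second result to nonamenable trees of bounded degree. Hermon \cite[Conjecture~1.3]{Her} conjectured a transition from transience to recurrence on every nonamenable graph of bounded degree.

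Chains with drift have been studied on particular graphs. Gantert and Schmidt \cite{GS} showed that for a biased nearest-neighbor walk on $\ZZ$ and i.i.d.\ frog counts, recurrence holds exactly when $\E\log^+\eta(x)=\infty$. D\"obler and Pfeifroth \cite{DP} gave a sufficient condition of the same kind on $\ZZ^d$. D\"obler, Gantert, H\"ofelsauer, Popov, and Weidner \cite{DGHPW} found recurrent and transient regimes for one frog per site on $\ZZ^d$, obtaining recurrence by comparison with percolation. Beckman, Frank, Jiang, Junge, and Tang \cite{BFJJT} studied a drift toward the root of a tree.

These methods leave a gap. The proofs on trees use the independence of the branches at a vertex. The percolation argument uses uniqueness of the infinite cluster, which on a nonamenable graph can fail at every parameter less than one.

\subsection*{Statement and discussion of results}

Let $G_P$ be the graph on $V$ in which distinct vertices $x$ and $y$ are adjacent when $P(x,y)+P(y,x)>0$. The chain has \emph{finite range} if $G_P$ is locally finite. It is \emph{transitive} if the permutations of $V$ that preserve $P$ act transitively. In that case the column sum
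\[
c(y)=\sum_{x\in V}P(x,y)
\]
is a constant $c$. A transitive graph has \emph{linear growth} if its balls of radius $r$ have $O(r)$ vertices, and \emph{superlinear growth} otherwise.

\begin{thm}\label{thm:main}
Let $P$ be an irreducible transitive chain of finite range.
\begin{enumerate}[(i)]
\item If $c<1$, or if $G_P$ has linear growth and $P$ is transient, then the frog model is almost surely transient for every $\lambda$.\label{main:t}
\item In all other cases, $P$ has a recurrent phase.\label{main:r}
\end{enumerate}
\end{thm}

For example, fix an end of the $(d+1)$-regular tree, $d\geq2$. Let the walk step toward this end with probability $p\in(0,1)$, and otherwise to a uniformly chosen other neighbor. Then $c=dp+(1-p)/d$, so there is a recurrent phase exactly when $p\geq1/(d+1)$. For a random walk on a group, with $P(x,y)=\mu(x^{-1}y)$, we always have $c=1$.

\begin{cor}
A finitely supported irreducible random walk on an infinite group has a recurrent phase unless the group is virtually cyclic and the walk is transient.
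\end{cor}

When the spectral radius $\rho(P)=\limsup_n P^n(o,o)^{1/n}$ is less than one, there is also a transient phase. Indeed, the usual comparison with a branching random walk (see \cite{HJJ16}) bounds the expected number of visits to $o$ by $\sum_n(1+\lambda)^{n+1}P^n(o,o)$. Thus every chain in case~(\ref{main:r}) with $\rho(P)<1$ has a critical density in $(0,\infty)$.

The recurrence proof does not require $P$ to be transitive, nor the frog counts to be Poisson. We need only that the $\eta(x)$ are independent and satisfy
\begin{equation}\label{eq:pgf}
\E t^{\eta(x)}\leq e^{-\lambda(1-t)}\qquad\text{for all $t\in[0,1]$ and $x\in V$.}
\end{equation}
This is domination of a Poisson variable in the generating function order used in \cite{HJJ17,JJ}. It holds, for instance, when each vertex has a fixed number $k\geq\lambda$ of frogs. A chain on the vertices of a graph has \emph{bounded range} if its steps have bounded length in the graph metric. It is \emph{uniformly irreducible} if there are $N$ and $\kappa>0$ such that $\max_{n\leq N}P^n(x,y)\geq\kappa$ for all adjacent $x$ and $y$.

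\begin{thm}\label{thm:graphs}
Let $G$ be an infinite connected graph of bounded degree that is either nonamenable, or transitive with superlinear growth. Let $P$ be a uniformly irreducible chain of bounded range on $G$, and suppose that $\pi P\geq\pi$ for some $\pi$ with $0<\inf\pi\leq\sup\pi<\infty$. If \eqref{eq:pgf} holds with $\lambda$ sufficiently large, then almost surely every vertex is visited and the frog model is recurrent.
\end{thm}

The theorem allows an arbitrary doubly stochastic drift subject to its range and irreducibility assumptions. For simple random walk, with $\pi$ the degree, it also gives the recurrent phase predicted by Hermon.

Our last two results concern unbounded steps. We write $|g|$ for word length.

\begin{thm}\label{thm:moments}
Let $\mu$ be the step distribution of an irreducible random walk on a finitely generated group $\Gamma$ that is not virtually cyclic. If $\Gamma$ is amenable, or if $\sum_g\mu(g)|g|^\delta<\infty$ for some $\delta>0$, then the conclusion of Theorem~\ref{thm:graphs} holds.
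\end{thm}

Some condition on the tails is necessary.

\begin{thm}\label{thm:counter}
There is an irreducible random walk on the free group of rank two for which the frog model is almost surely transient for every $\lambda$.
\end{thm}

The main work is the nonamenable case. Many frogs arriving at a vertex wake a large region around it, and a large woken region sends back more frogs. On trees, this feedback is captured by a recursive distributional equation \cite{HJJ17,HJJ16}. We have no such equation, and we get independence from a different source. After $n$ steps the reversed chain is spread over exponentially many vertices, so local events of range $\sqrt n$ around its position average out with very high probability.

\section{Recurrence for nonamenable graphs}\label{sec:nonamenable}

The plan is to show by induction on $r$ that a woken ball $B(x,r)$ wakes $B(x,r+1)$, except with probability exponentially small in $r$. For this it is enough to have exponentially many frogs arrive at $x$. By Lemmas~\ref{lem:reverse} and~\ref{lem:unvisited}, these frogs are available if the reversed walk from $x$ spends an exponentially long time at woken vertices. In Proposition~\ref{prop:balls} we use the induction hypothesis to carry a much smaller woken ball along the reversed walk, and we show that this succeeds along most of its paths.

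Throughout this section and the next, $G$ is an infinite connected graph on $V$ with degrees at most $\Delta$. We write $d$ for its metric and $B(x,r)$ for its closed balls, so that $|B(x,r)|\leq\Delta^{r+1}$. The frog counts are independent and satisfy \eqref{eq:pgf}. We assume that there are positive constants $N$, $\kappa$, and $A$ such that
\begin{enumerate}
\item[(A1)] $P^N(x,y)\geq\kappa$ whenever $d(x,y)\leq1$;
\item[(A2)] $1\leq c(y)\leq A$ for all $y$.
\end{enumerate}
In the nonamenable case we also need to control long steps.
\begin{enumerate}
\item[(A3)] There are $\delta>0$ and paths $\gamma(x,y)$ in $G$ from $x$ to $y$, of lengths $|\gamma(x,y)|$, such that for all $z\in V$ and $t\geq1$,
\[
\sum_{y\colon|\gamma(z,y)|>t}P(y,z)\leq At^{-\delta}
\qquad\text{and}\qquad
\sum_{\substack{x,y\colon|\gamma(x,y)|\leq t\\ z\in\gamma(x,y)}}P(y,x)\leq At.
\]
\end{enumerate}

\begin{prop}\label{prop:nonamenable}
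Suppose that $G$ is nonamenable and that \textup{(A1)--(A3)} hold. If $\lambda$ is sufficiently large, then almost surely every vertex is visited and the frog model is recurrent.
\end{prop}

If $P$ is recurrent, then the initial frog alone visits every vertex infinitely often. We therefore assume that $P$ is transient. We assign each frog its trajectory in advance, whether or not it ever wakes.

\subsection{The reversed walk}

Let $F(x,y)$ be the probability that the chain started at $x$ ever hits $y$, with $F(x,x)=1$. By (A1) and the strong Markov property,
\begin{equation}\label{eq:harnack}
F(z,y)\geq\kappa^{d(x,y)}F(z,x).
\end{equation}
Define $Q(x,y)=P(y,x)/c(x)$. This matrix is stochastic, and $Q(x,y)\leq P(y,x)$ by (A2), so its column sums are at most one. The \emph{reversed walk} $(Y_n)$ is the Markov chain with matrix $Q$, taken independent of the frogs. We write $\Q_x$ for its law when $Y_0=x$.

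\begin{lemma}\label{lem:reverse}
The quantity $g(x)=\sum_nQ^n(x,x)$ is finite, and for every $S\subseteq V$,
\[
\sum_{z\in S}F(z,x)\geq\frac1{g(x)}\sum_{n\geq0}\Q_x[Y_n\in S].
\]
\end{lemma}

\begin{proof}
The $Q$-weight of a path is at most the $P$-weight of its reversal. Hence $Q^n(x,x)\leq P^n(x,x)$, and $g(x)<\infty$. Splitting paths at their last visit to $x$ shows that $\sum_nQ^n(x,z)$ is $g(x)$ times the total $Q$-weight of the paths from $x$ to $z$ that do not return to $x$. The reversals of these paths have total $P$-weight $F(z,x)$. Now sum over $z\in S$.
\end{proof}

By \eqref{eq:pgf},
\begin{equation}\label{eq:miss}
\P[\text{no frog from $x$ has $y$ on its trajectory}]=\E\bigl(1-F(x,y)\bigr)^{\eta(x)}\leq e^{-\lambda F(x,y)}.
\end{equation}
Here and below, the frogs \emph{from} $x$ are the $\eta(x)$ frogs that start asleep there. Lemma~\ref{lem:reverse} with $S=V$ gives $\sum_xF(x,o)=\infty$. By \eqref{eq:miss} and the Borel--Cantelli lemma, infinitely many trajectories contain $o$. Thus the model is almost surely recurrent on the event that every vertex is visited.

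Nonamenability enters only through the following standard estimate; compare \cite[Section~10]{Woe}.

\begin{lemma}\label{lem:decay}
If $G$ is nonamenable, there are $A'<\infty$ and $\beta\in(0,1)$ such that $\|Q^n\|\leq A'\beta^n$ on $\ell^2(V)$. In particular, $Q^n(x,y)\leq A'\beta^n$ and $g(x)\leq\bar g:=A'/(1-\beta)$.
\end{lemma}

\begin{proof}
Let $M$ be the symmetric stochastic matrix with $M(x,y)=1/\Delta$ for adjacent vertices and the remaining mass on the diagonal. Since its entries are nonnegative, its norm is the top of its spectrum, which is less than one by Cheeger's inequality. By (A1) and (A2), we have $Q^N\geq\kappa'M$ entrywise, where $\kappa'=\kappa A^{-N}$. The nonnegative matrix $Q^N-\kappa'M$ has row and column sums at most $1-\kappa'$, and hence norm at most $1-\kappa'$. So $\|Q^N\|\leq1-\kappa'+\kappa'\|M\|<1$. In the same way $\|Q\|\leq1$, and the lemma follows.
\end{proof}

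\subsection{Unvisited vertices}

For $S,\Lambda\subseteq V$, let $C_\Lambda(S)$ be the set of vertices reached if we wake $S$ and keep only the frogs from $\Lambda$. Formally, it is the smallest set $C\supseteq S$ that contains the trajectory of every frog from $C\cap\Lambda$. It is increasing in $S$ and in $\Lambda$, and $C_\Lambda(C_\Lambda(S))=C_\Lambda(S)$. The set of vertices visited in the frog model is $C_V(S)$ with $S$ the range of the initial frog.

The next lemma applies \eqref{eq:miss} to this random set.

\begin{lemma}\label{lem:unvisited}
Fix $S,\Lambda\subseteq V$ and $y\in V$. Let $C=C_\Lambda(S)$ and $H=\sum_{z\in C\cap\Lambda}F(z,y)$. Then
\[
\P[y\notin C,\ H\geq t]\leq e^{-\lambda t}\qquad\text{for all $t\geq0$.}
\]
\end{lemma}

\begin{proof}
Enumerate $V$. At each step, take the first unexamined vertex of $\Lambda$ that lies in $S$ or on a trajectory already revealed, and reveal the trajectories of its frogs. This lists the vertices of $C\cap\Lambda$ as $z_1,z_2,\ldots$. Let
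\[
M_k=\ind{\text{no frog from $z_1,\ldots,z_k$ hits $y$}}\exp\Bigl(\lambda\sum_{i\leq k}F(z_i,y)\Bigr),
\]
held constant once the list ends. Given the first $k$ steps, the vertex $z_{k+1}$ is determined and its frogs have their original law. So $(M_k)$ is a supermartingale by \eqref{eq:miss}. On the event $y\notin C$ it converges to $e^{\lambda H}$, and Fatou's lemma gives $\E[e^{\lambda H};\,y\notin C]\leq1$.
\end{proof}

\subsection{Growing a ball}

We need a concentration bound for sums of local events. The proof is the coloring argument of Janson \cite{Jan}.

\begin{lemma}\label{lem:concentration}
Let $R\geq0$ be an integer. For each $z\in V$, let $I_z$ be an indicator determined by the frogs from $B(z,R)$, and let $0\leq\nu(z)\leq w$. If $Z=\sum_z\nu(z)I_z$ has finite mean, then for $t\geq0$,
\[
\P[Z\geq2\E Z+t]\leq\exp\Bigl(-\frac{t}{\Delta^{2R+1}w}\Bigr).
\]
\end{lemma}

\begin{proof}
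Color $V$ greedily with $\chi=\Delta^{2R+1}$ colors so that distinct vertices of the same color are more than $2R$ apart. The contribution $Z^{(j)}$ of color $j$ is a sum of independent terms. Since $e^s-1\leq2s$ on $[0,1]$, we have $\E\exp(Z^{(j)}/w)\leq\exp(2\E Z^{(j)}/w)$. H\"older's inequality gives $\E\exp(Z/(\chi w))\leq\exp(2\E Z/(\chi w))$, and Markov's inequality finishes the proof.
\end{proof}

Fix integers $K\geq2/\delta$ and $b\geq2/\kappa$. For integers $r\geq0$, set
\[
R_r=b^{(K+2)r},\qquad \varepsilon_r=R_{r+1}^{-2(K+3)}.
\]
Note that $R_r\geq r$ and $\sum_r\varepsilon_r\leq1/2$. Define the event
\[
E_r(x)=\bigl\{B(x,r+1)\subseteq C_{B(x,R_r)}(B(x,r))\bigr\},
\]
which is determined by the frogs from $B(x,R_r)$.

\begin{prop}\label{prop:balls}
Under the assumptions of Proposition~\ref{prop:nonamenable}, if $\lambda$ is sufficiently large, then $\P[E_r(x)^c]\leq\varepsilon_r$ for all $r\geq0$ and $x\in V$.
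\end{prop}

\begin{proof}
We use induction on $r$. The inductive step will work for all $\lambda\geq1$ once $r$ exceeds some $r_0$ depending only on $\Delta,\kappa,A,A',\beta,K$, and $b$. Each vertex at distance $r+1$ from $x$ has a neighbor in $B(x,r)$, so \eqref{eq:miss} gives $\P[E_r(x)^c]\leq\Delta^{r+2}e^{-\lambda\kappa}$. Taking $\lambda$ large therefore settles all $r\leq r_0$.

Now let $r>r_0$, and assume the bound for all smaller radii and all centers. Fix $x$, and put
\[
\Lambda=B(x,R_r),\qquad C=C_\Lambda(B(x,r)),\qquad T=b^r,\qquad m=\bigl\lfloor(r/2)^{1/(K+1)}\bigr\rfloor.
\]
For $n\geq1$, let $\ell(n)$ be the largest integer $\ell$ with $R_\ell\leq\sqrt n$. This will be the radius of the ball that we carry along the reversed walk at time $n$. From the definitions,
\begin{equation}\label{eq:ell}
\ell(n+1)\leq\ell(n)+1,\qquad\varepsilon_{\ell(n)}\leq n^{-K-3},\qquad\text{and}\qquad\ell(n)<r\text{ for }n\leq T.
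\end{equation}

\smallskip\noindent\emph{Step 1: failures carry little weight.}
Start the reversed walk at $x$, and let $\gamma_n=\gamma(Y_n,Y_{n+1})$. For $m\leq n<T$, define
\[
\nu_n(z)=\Q_x\bigl[z\in\gamma_n,\ |\gamma_n|\leq n^K\bigr],\qquad Z_n=\sum_{z}\nu_n(z)\ind{E_{\ell(n)}(z)\text{ fails}}.
\]
The weights $\nu_n$ are deterministic, and $Z_n$ is a function of the frogs. As $\sum_z\nu_n(z)\leq2n^K$, the induction hypothesis and \eqref{eq:ell} give $\E Z_n\leq2n^{-3}$. By Lemma~\ref{lem:decay} and the second inequality of (A3),
\[
\nu_n(z)\leq A'\beta^n\sum_{\substack{y,y'\colon|\gamma(y,y')|\leq n^K\\ z\in\gamma(y,y')}}Q(y,y')\leq AA'n^K\beta^n.
\]
We apply Lemma~\ref{lem:concentration} with $R=R_{\ell(n)}\leq\sqrt n$. If $r_0$ is large, then so is every $n\geq m$, and
\[
\P[Z_n\geq n^{-2}]\leq\exp\Bigl(-\frac{n^{-2}-4n^{-3}}{\Delta^{2\sqrt n+1}AA'n^K\beta^n}\Bigr)\leq\exp(-n^{K+2}).
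\]
Let $\mathcal G$ be the event that $Z_n<n^{-2}$ for all $m\leq n<T$. Since $m^{K+2}/r\to\infty$ while $\log(1/\varepsilon_r)$ grows linearly in $r$, for large $r_0$ we have
\begin{equation}\label{eq:G}
\P[\mathcal G^c]\leq2\exp(-m^{K+2})\leq\varepsilon_r/2.
\end{equation}

\smallskip\noindent\emph{Step 2: on $\mathcal G$, the reversed walk usually stays in $C$.}
Call a path of the reversed walk \emph{clear} if
\begin{itemize}
\item $|\gamma_n|\leq\max(n,m)^K$ for all $0\leq n<T$, and
\item $E_{\ell(n)}(z)$ holds for all $m\leq n<T$ and all $z\in\gamma_n$.
\end{itemize}
By the first inequality of (A3) and $K\delta\geq2$, the first condition fails with probability at most $A\sum_n\max(n,m)^{-2}\leq3A/m$. Given the frogs, the probability that the first condition holds and the second fails is at most $\sum_{m\leq n<T}Z_n$, which on $\mathcal G$ is at most $2/m$. So for large $r_0$, on $\mathcal G$ the walk is clear with $\Q_x$-probability at least $1/2$.

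We claim that a clear path has $Y_0,\ldots,Y_T\in C\cap\Lambda$. Since $m^{K+1}\leq r/2$, the vertices $Y_0,\ldots,Y_m$ lie within distance $r/2$ of $x$. Also $\ell(m)\leq r/2$, so $B(Y_m,\ell(m))\subseteq B(x,r)\subseteq C$.

Suppose now that $B(Y_n,\ell(n))\subseteq C$ for some $m\leq n<T$, and write $\ell=\ell(n)$. Every $z\in\gamma_n$ lies within distance $T^{K+1}$ of $x$. Since $T^{K+1}+\sqrt T\leq R_r$, we have $B(z,R_\ell)\subseteq\Lambda$. If $B(z,\ell)\subseteq C$, the event $E_\ell(z)$ therefore gives
\[
B(z,\ell+1)\subseteq C_{B(z,R_\ell)}(B(z,\ell))\subseteq C_\Lambda(C)=C.
\]
The ball $B(z,\ell+1)$ contains the ball of radius $\ell$ about the next vertex of $\gamma_n$. Repeating this along $\gamma_n$, including at its last vertex, gives $B(Y_{n+1},\ell+1)\subseteq C$. By \eqref{eq:ell}, $B(Y_{n+1},\ell(n+1))\subseteq C$, and the claim follows by induction on $n$.

\smallskip\noindent\emph{Step 3: the woken frogs cover the larger ball.}
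By Step~2, on $\mathcal G$ we have $\sum_n\Q_x[Y_n\in C\cap\Lambda]\geq T/2$. Lemma~\ref{lem:reverse} and \eqref{eq:harnack} then show that for every $y\in B(x,r+1)$,
\[
\sum_{z\in C\cap\Lambda}F(z,y)\geq\frac{\kappa^{r+1}T}{2\bar g}\geq\frac{\kappa2^r}{2\bar g}.
\]
By Lemma~\ref{lem:unvisited}, a union bound over $y$, and $\lambda\geq1$,
\[
\P[\mathcal G\cap E_r(x)^c]\leq\Delta^{r+2}\exp\Bigl(-\frac{\kappa2^r}{2\bar g}\Bigr)\leq\varepsilon_r/2
\]
for large $r_0$. Together with \eqref{eq:G}, this completes the induction.
\end{proof}

\subsection{Proving recurrence}

\begin{proof}[Proof of Proposition~\ref{prop:nonamenable}]
Call $x$ a \emph{source} if $E_r(x)$ holds for all $r\geq0$. If a source is visited, then so is every vertex. It suffices to show that the range of the initial frog almost surely contains a source.

This range is infinite and independent of the other frogs, and we condition on it. Given $j$ and $k$, choose $j$ of its vertices at mutual distances greater than $2R_k$. The events $\bigcap_{r\leq k}E_r(x)$ at these vertices are independent, and each has probability at least $1/2$ by Proposition~\ref{prop:balls}. So the probability that none of the chosen vertices is a source is at most
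\[
2^{-j}+j\sum_{r>k}\varepsilon_r.
\]
Let $k\to\infty$ and then $j\to\infty$.
\end{proof}

\section{Recurrence for amenable graphs}\label{sec:amenable}

Here we compare with percolation, as is done on $\ZZ^d$ in \cite{DGHPW}. We use two known theorems about Bernoulli site percolation on a connected, locally finite, transitive graph. If the graph has superlinear growth, then the critical probability $p_c$ is less than one \cite{DGRSY}. If it is amenable, then there is almost surely at most one infinite cluster \cite{BK,GKN}. See \cite[Chapter~7]{LP} for the second theorem in this form, and for the equivalence of the bond and site versions of $p_c<1$.

\begin{prop}\label{prop:amenable}
Suppose that $G$ is amenable and transitive with superlinear growth, and that \textup{(A1)} and \textup{(A2)} hold. If $\lambda$ is sufficiently large, then almost surely every vertex is visited and the frog model is recurrent.
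\end{prop}

\begin{proof}
As before, we may assume that $P$ is transient, and it is enough to show that every vertex is visited. Call $x$ \emph{open} if each neighbor of $x$ lies on the trajectory of some frog from $x$. These events are independent, and by \eqref{eq:miss} they have probability at least $1-\Delta e^{-\lambda\kappa}$. For large $\lambda$, we can thin the open vertices to get a Bernoulli percolation with parameter greater than $p_c$. Let $\mathcal K$ be its unique infinite cluster. If one vertex of $\mathcal K$ is visited, then all are.

Any fixed infinite set $S\subseteq V$ almost surely meets $\mathcal K$ infinitely often. Indeed, each vertex lies in an infinite cluster with the same positive probability, so by Fatou's lemma the event that infinitely many vertices of $S$ lie in infinite clusters has positive probability. Changing the states of finitely many vertices changes the union of the infinite clusters by a finite set. So this is a tail event, and it has probability one.

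Applying this to the range of the initial frog shows that all of $\mathcal K$ is visited. Next fix $y$, and apply it to the range of the reversed walk from $y$. We get $\sum_n\Q_y[Y_n\in\mathcal K]=\infty$ almost surely, and hence $\sum_{z\in\mathcal K}F(z,y)=\infty$ by Lemma~\ref{lem:reverse}. Now use Lemma~\ref{lem:unvisited} with $\Lambda=V$ and $S$ the range of the initial frog, and let $t\to\infty$. It follows that $y$ is almost surely visited.
\end{proof}

It remains to check (A1)--(A3) for the chains in our theorems. Given $\alpha\colon V\to(0,1]$, consider the lazy chain
\[
P_\alpha(x,y)=\alpha(x)P(x,y)+(1-\alpha(x))\ind{x=y}.
\]
Its trajectories are those of $P$ with finite pauses inserted. Replacing $P$ by $P_\alpha$ changes neither the visited set nor the recurrence of the frog model.

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
Take $\alpha=\pi/(2\sup\pi)$. Then $P_\alpha\geq(\inf\alpha)P$ and $P_\alpha(x,x)\geq1/2$, so uniform irreducibility of $P$ gives (A1) for $P_\alpha$. The column sum of $P_\alpha$ at $y$ is $(\alpha P)(y)+1-\alpha(y)\geq1$. If the steps have length at most $L$, this sum is at most $\Delta^{L+1}$, giving (A2). For (A3), let the paths be geodesics. Both sums in (A3) are at most $\Delta^{L+1}$, and the first vanishes for $t\geq L$. Now apply Proposition~\ref{prop:nonamenable} or~\ref{prop:amenable}.
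\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
Let $G$ be a Cayley graph of $\Gamma$. It has superlinear growth because $\Gamma$ is not virtually cyclic. Replace the walk by its lazy version with $\alpha=1/2$. Then (A1) holds by irreducibility and invariance, and $c=1$. If $\Gamma$ is amenable, Proposition~\ref{prop:amenable} applies.

Otherwise, choose a geodesic from the identity to each element, and translate these on the left to define $\gamma(x,y)$. The first inequality in (A3) is Markov's inequality. For the second, fix $g=y^{-1}x$ with $|g|\leq t$. There are $|g|+1\leq2t$ pairs $(x,y)$ with this value of $y^{-1}x$ and with $z\in\gamma(x,y)$, and each contributes $\mu(g)$. So the sum is at most $2t$, and Proposition~\ref{prop:nonamenable} applies.
\end{proof}

\section{Transience for the exceptional chains}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with (\ref{main:r}). If $P$ is recurrent there is nothing to prove. Otherwise $c\geq1$ and $G_P$ has superlinear growth. By transitivity and local finiteness, $P$ is uniformly irreducible on $G_P$, so Theorem~\ref{thm:graphs} applies with $\pi=1$.

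For (\ref{main:t}), suppose first that $c<1$. Since $\sum_xP^n(x,o)=c^n$, the expected total number of visits to $o$ by all trajectories is at most $(1+\lambda)/(1-c)$, and the model is transient.

Suppose next that $G_P$ has linear growth and $P$ is transient. By Trofimov's theorem \cite{Tro}, the automorphism group of $G_P$ preserves a partition of $V$ into finite blocks, and the group it induces on the blocks is virtually $\ZZ$ with finite stabilizers. The permutations preserving $P$ act transitively, so one of them, say $\tau$, induces an element of infinite order. Then $\tau$ has finitely many orbits on $V$, all infinite. Choose a representative $v$ of each orbit, and say that $\tau^kv$ has \emph{level} $k$.

The orbit occupied by a frog is an irreducible finite Markov chain, and its level is a Markov additive process with bounded increments. If this process had zero drift, then the levels at successive returns to one orbit would form a mean-zero random walk on $\ZZ$, making $P$ recurrent. Replacing $\tau$ by $\tau^{-1}$ if needed, we may thus assume that the drift is positive. By the large deviation bound for finite Markov chains, the probability that a frog ever falls $j$ levels below its starting point decays exponentially in $j$.

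We finish as on $\ZZ$ \cite{GS}. The number of sleeping frogs that start at level $k$ or above and whose trajectories go below level $k$ is Poisson, with a finite mean that does not depend on $k$. By the ergodic theorem, it is zero for infinitely many negative $k$. Choose such a $k$ below all levels reached by the initial frog. Then no frog below level $k$ ever wakes. For each fixed $k$, the expected number of visits to $o$ by the trajectories starting at level $k$ or above is finite. So the model is almost surely transient.
\end{proof}

\section{A random walk on the free group without a recurrent phase}

Let $\Gamma$ be the free group on generators $a$ and $b$, with $o$ the identity. Let $\mu$ be a probability measure supported on $\{a^{-1},b,b^{-1}\}\cup\{a^j\colon j\geq1\}$ that charges each of $a^{\pm1}$ and $b^{\pm1}$ and satisfies
\begin{equation}\label{eq:tail}
\sum_{j>t}\mu(a^j)\geq\frac3{\log\log t}\qquad\text{for all large $t$.}
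\end{equation}
The reversed walk then makes very long steps $a^{-j}$, which frogs can follow only one letter at a time. We will show that the frogs are stopped along every long run of the letter $a^{-1}$.

Fix $\lambda$ and a large integer $n_0$. For a reduced word $x$, let $m(x)=|x|+n_0$ and $W(x)=\log\log m(x)$. Let $T(x)$ be the set of words having $x$ as a prefix. A \emph{stem} is a word that is empty or ends in $b^{\pm1}$. Define
\[
D=\Gamma\setminus\bigcup_{\text{stems }u}T\bigl(ua^{-m(u)^4}\bigr).
\]

\begin{lemma}\label{lem:flux}
If $n_0$ is large, then for every $y\in D$, the expected number of frogs from $D$ whose trajectories reach $y$ before leaving $D$ is at most $\lambda W(y)$.
\end{lemma}

\begin{proof}
Here $Q(x,y)=P(y,x)$. Reversing paths, the expectation in question is at most $\lambda$ times the expected time for the reversed walk from $y$ to leave $D$.

Let $x\in D$ and $m=m(x)$. Write $x=ua^k$ with $u$ a stem and $|k|\leq m$. A step $a^{-j}$ with $j>2m^4$ leaves $D$, since $j-k\geq m(u)^4$. By \eqref{eq:tail}, the reversed walk takes such a step with probability at least $3/(W(x)+2)$. Any other step leads to a word $x'$ with $m(x')\leq m^5$, so that $W(x')\leq W(x)+2$. Therefore
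\[
\sum_{x'\in D}Q(x,x')W(x')\leq\Bigl(1-\frac3{W(x)+2}\Bigr)(W(x)+2)=W(x)-1.
\]
Iterating this inequality bounds the expected exit time from $y$ by $W(y)$.
\end{proof}

If $z$ ends in $a^{-1}$, then a frog can enter $T(z)$ only by stepping from $za$ to $z$, because $a^{-1}$ is the only step containing that letter. It follows that $F(x,xa^{-j})=\theta^j$, where $\theta=F(o,a^{-1})$. Lemma~\ref{lem:decay}, applied to the lazy walk, shows that the Green function is a bounded operator on $\ell^2(\Gamma)$. Hence the walk is transient and $\theta<1$.

For a stem $u\in D$ with $m=m(u)$, define its \emph{checkpoints} to be $z_i=ua^{-im^2}$ for $1\leq i\leq m^2$. A frog \emph{breaches} $z_i$ if it starts in $D\setminus T(z_i)$ and its trajectory reaches $z_i$ no later than its first exit from $D$.

\begin{lemma}\label{lem:checkpoints}
If $n_0$ is large, then for every stem $u\in D$, the probability that all its checkpoints are breached by sleeping frogs is at most $8^{-m(u)}$.
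\end{lemma}

\begin{proof}
Let $m=m(u)$ and $s=\lambda(W(u)+2)$. A frog that breaches $z_i$ reaches $z_ia$ before leaving $D$. By Lemma~\ref{lem:flux}, the expected number of such frogs is at most $s$. A frog that breaches both $z_i$ and a later checkpoint must travel from $z_i$ to $z_{i+1}$ after breaching $z_i$. So the expected number of frogs that breach more than one checkpoint of $u$ is at most $m^2s\theta^{m^2}$.

For $1\leq i\leq m^2$, the numbers of frogs that breach $z_i$ and no other checkpoint of $u$ are independent Poisson variables with means at most $s$. The probability in the lemma is therefore at most
\[
m^2s\theta^{m^2}+\exp\bigl(-m^2e^{-s}\bigr).
\]
Since $e^{-s}=(e^2\log m)^{-\lambda}$, this is less than $8^{-m}$ for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Consider first the model with no extra frog, started by waking the frogs from $o$. There are at most $4^n$ stems of length $n$. By Lemma~\ref{lem:checkpoints}, with probability at least $1-2\cdot8^{-n_0}$ every stem $u\in D$ has an unbreached checkpoint $z(u)$. On this event, let
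\[
D'=\Gamma\setminus\bigcup_{\text{stems }u\in D}T(z(u)).
\]
Then $o\in D'$. Also $D'\subseteq D$: if $x\notin D$ and $ua^{-m(u)^4}$ is its shortest prefix of this form, then $u\in D$ and $x\in T(z(u))$.

No frog from $D'$ leaves $D'$, since at its first exit it would breach some $z(u)$. Thus every frog that wakes stays in $D$ forever. By Lemma~\ref{lem:flux}, only finitely many of them visit $o$, and each does so finitely often. Letting $n_0\to\infty$ shows that this model is almost surely transient. Adding the extra frog replaces $\eta(o)$ by $1+\eta(o)$, whose law is absolutely continuous with respect to that of $\eta(o)$. So the original model is almost surely transient as well.
\end{proof}

\section{Open questions}

Theorem~\ref{thm:main} decides when the critical density is finite. It does not decide when the critical density is positive, for which we have only the sufficient condition $\rho(P)<1$.

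\begin{question}
Let $P$ be an irreducible transitive chain of finite range with $\rho(P)=1$. Is the frog model recurrent for every $\lambda>0$?
\end{question}

There is also a gap between Theorems~\ref{thm:moments} and~\ref{thm:counter}. In Lemma~\ref{lem:checkpoints}, a run of length $n$ is likely to be blocked because far fewer than $\log n$ frogs reach each of its vertices. This points to the logarithmic moment as a possible dividing line.

\begin{question}
Does every irreducible random walk on a finitely generated nonamenable group with $\sum_g\mu(g)\log(1+|g|)<\infty$ have a recurrent phase?
\end{question}

\end{document}
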